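# Non-uniqueness in the Alexandrov–Chern problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed strictly convex hypersurface in $\mathbb R^{n+1}$ is determined up to translation by any elementary symmetric function of its principal radii, given as a function of the normal. We settle the corresponding question for the principal curvatures. For every $n\ge3$ and $1\le k\le n-1$, arbitrarily many non-congruent, origin-symmetric, real-analytic strictly convex hypersurfaces have the same $k$th mean curvature at points with the same normal. More generally, Alexandrov's uniqueness theorem for surfaces fails in every higher dimension for every curvature function that is elliptic on the closed positive cone. For $k\le n-2$ we also find the exact range of $p\ge1$ in which the prescribed $L_p$ curvature problem has unique solutions.

## 1. Introduction

An *ovaloid* is a smooth closed hypersurface in $\mathbb R^{n+1}$ with positive principal curvatures $\kappa=(\kappa_1,\dots,\kappa_n)$. We regard $\kappa$ and the support function $h$ as functions of the outer normal $\nu\in\mathbb S^n$. Let $H_k$ be the $k$th elementary symmetric polynomial of $\kappa$. Consider
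$$h^{p-1}F(\kappa)=f(\nu),\tag{1}$$
where $F$ is smooth, symmetric and *elliptic*, meaning that $\partial F/\partial\kappa_i>0$ for all $i$.

For $F=H_n/H_{n-j}$, this is the $L_p$ Christoffel–Minkowski problem. Ivaki [11] solves it for a class of data by a curvature flow, and the last step of his convergence proof is a uniqueness theorem. The companion problem, with $F=H_k$ and $p=1$, goes back to Alexandrov [1] and Chern [4]. It includes prescribing the mean curvature or the scalar curvature as a function of the normal. We ask whether these data determine the ovaloid.

### Previous results

* For $n=2$ and $p=1$, every elliptic $F$ determines the ovaloid up to translation. This is Alexandrov's uniqueness theorem; see [1, 8].
* In all dimensions, the same holds for $F=H_n/H_{n-j}$, and in particular for $H_n$. This is the Alexandrov–Fenchel–Jessen theorem; see [4, 17]. Lutwak [12] proved the $L_p$ version. Cabezas-Moreno [3] recently proved uniqueness for combinations of elementary symmetric functions of the radii whose coefficients are log-concave without internal zeros.
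* For $F=H_k$ and any smooth positive even $f$, solutions exist. This is due to Guan and Guan [7] for $p=1$, and to Hu and Ivaki [10] for $1<p<k+1$.
* The linear fact behind Alexandrov's theorem is that $1$-homogeneous solutions of uniformly elliptic equations $a^{ij}u_{ij}=0$ in $\mathbb R^3$ are linear. It fails in $\mathbb R^4$; see [9]. This blocks the two-dimensional proof, but it does not give a counterexample for a given $F$.

To my knowledge, uniqueness for $H_k$ had not been decided for any $n\ge3$ and $k<n$.

### New results

**Theorem A.** *Let $n\ge3$, $1\le k\le n-1$ and $N\in\mathbb N$. There are a positive, even, real-analytic function $f$ on $\mathbb S^n$ and $N$ pairwise non-congruent, origin-symmetric, real-analytic ovaloids in $\mathbb R^{n+1}$, all satisfying $H_k=f(\nu)$.*

With the classical theorems, this gives the complete answer: **$H_k$, as a function of the normal, determines every ovaloid up to translation if and only if $k=n$ or $n\le2$.**

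For $k\le n-2$, Theorem A is a case of a more general statement. Let $\mathcal C$ be the set of $\kappa\in[0,\infty)^n$ with at most two zero entries.

**Theorem B.** *Let $n\ge3$, and let $F$ be smooth, symmetric and elliptic on a neighbourhood of $\mathcal C$. Suppose that either $p=1$, or $F$ is homogeneous of degree $k$ and $1<p<k+1$. Then for every $N$ there is a smooth even $f$ for which (1) is solved by $N$ pairwise non-congruent origin-symmetric ovaloids.*

*The ovaloids can be taken arbitrarily close to the unit sphere in the Hausdorff distance. If $F$ is real-analytic, then $f$ and the ovaloids can be taken real-analytic.*

For example, Theorem B applies to $H_k/H_l$ with $0\le l<k\le n-2$, and, with $p=1$, to $\sum\arctan\kappa_i$. The Christoffel–Minkowski functions escape it because they lose ellipticity when a curvature vanishes.

The bound $p<k+1$ is sharp. Let $h_1,h_2$ be positive solutions and let $t=\max h_1/h_2$. Comparing curvatures at the maximum point gives $t^{p-1-k}\le1$. Hence solutions are unique for $p>k+1$. For $p=k+1$ they are unique up to dilation, by the strong maximum principle. I make no claim about $F=H_{n-1}$ with $1<p<n$.

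### Method

Section 3 shows that one suitably degenerate solution produces arbitrarily many solutions. Section 4 obtains a degenerate solution by nearly flattening the sphere in two directions along a great $(n-2)$-sphere. This proves Theorem B.

The case $k=n-1$ is critical, and the symmetric construction fails there. In Sections 5 and 6 we let $f$ oscillate on two small scales and in two directions. The averaged equation then has a degenerate solution.

Several standard ideas are used: needle variations [16], two-scale expansions [2], perturbed test functions [5], and iterated rank-one laminates, as in [15]. Detecting non-uniqueness through an eigenvalue of the linearization is familiar from the $L_p$ Minkowski problem [13]. The linear elliptic theory we need is in [6].

## 2. Preliminaries

### Equations and regular solutions

Put $W_u=\nabla^2u+ug$, where $g$ is the round metric. If $u$ is smooth and $W_u>0$, then $u$ is the support function of an ovaloid whose principal radii are the eigenvalues of $W_u$.

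An *equation* is a smooth function $E(\nu,u,W)$ with $\partial E/\partial W$ positive definite. It is defined on an open set of triples with $u>0$ and $W$ a positive definite form on $T_\nu\mathbb S^n$. A *solution* is a smooth function $u$ with $E(\nu,u,W_u)=0$. Thus (1) corresponds to $E=f(\nu)-u^{p-1}F(W^{-1})$. Only the zero set of $E$ matters, so linearizations are taken up to a positive factor.

Let $E$ be invariant under a compact group $\Gamma\subset O(n+1)$. A solution is *$\Gamma$-regular* if it is invariant and its linearization is injective on invariant functions. The linearization has index zero, so it is then an isomorphism from invariant $C^{2,1/2}$ functions to invariant $C^{0,1/2}$ functions.

**Reduction.** It suffices to find a smooth $\Gamma$-invariant $f$ for which (1) has $N$ $\Gamma$-regular solutions with distinct minima, where $\Gamma$ is a group whose invariant functions are even.

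Indeed, the minimum of an even support function is the inradius, so the ovaloids are not congruent. By the implicit function theorem, the $N$ solutions persist when $f$ is replaced by a nearby invariant polynomial. If $F$ is analytic, they are then analytic [14].

### Radial functions

Let $a,b\ge1$ with $a+b=n-1$, and write
$$\nu=(\cos\theta\,\nu_1,\ \sin\theta\,\nu_2),\qquad \nu_1\in\mathbb S^a,\quad\nu_2\in\mathbb S^b,\quad 0\le\theta\le\pi/2 .$$
We call functions of $\theta$ *radial*. They are even, and they are exactly the invariant functions of $\Gamma_*=SO(a+1)\times O(b+1)$.

For a radial support function $h$, put
$$x=h\cos\theta-h'\sin\theta,\qquad y=h\sin\theta+h'\cos\theta .$$
The principal radii are
$$r_0=h''+h,\qquad r_1=\frac{x}{\cos\theta}\quad(a\text{ times}),\qquad r_2=\frac{y}{\sin\theta}\quad(b\text{ times}).$$
From now on $\kappa_i=1/r_i$ for $i=0,1,2$. We have $x'=-r_0\sin\theta$ and $y'=r_0\cos\theta$.

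For a radial variation $v$, put
$$\xi=v\cos\theta-v'\sin\theta,\qquad \eta=v\sin\theta+v'\cos\theta,$$
$$\alpha_0=\frac{v''+v}{r_0},\qquad\alpha_1=\frac\xi x,\qquad\alpha_2=\frac\eta y .$$
Then $\alpha_i$ is the variation of $\log r_i$, and
$$v=\xi\cos\theta+\eta\sin\theta,\qquad \xi'=\alpha_0x',\qquad \eta'=\alpha_0y'.\tag{2}$$
The linearization of (1) is
$$Lv=\omega_0\alpha_0+\omega_1\alpha_1+\omega_2\alpha_2-(p-1)F\,\frac vh,\tag{3}$$
where $\omega_i>0$ is the sum of $\kappa\,\partial F/\partial\kappa$ over the curvatures of type $i$.

We will use the support function of a flat ellipsoid,
$$q=\sqrt{\sin^2\theta+\delta^2\cos^2\theta}\quad(0<\delta<1),\qquad (r_0,r_1,r_2)=\Big(\frac{\delta^2}{q^3},\frac{\delta^2}{q},\frac1q\Big).\tag{4}$$

### One-sided solutions

Let $L$ be the linearization of any $\Gamma_*$-invariant equation at a radial solution. On a sufficiently thin tube $\{\theta\le\theta_0\}$, the maximum principle holds for $L$. So the Dirichlet problem with boundary value $1$ has a unique solution, which is positive and radial. Continue it by the ODE to a solution $v_0$ of $Lv_0=0$ on $[0,\pi/2)$. Define $v_1$ on $(0,\pi/2]$ in the same way from the other end. We need two facts.

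**Comparison.** *Let $w$ be radial, $C^1$ and piecewise smooth on the tube $\{\theta\le T\}$. If $Lw\ge0$ and $w(0)>0\ge w(T)$, then $v_0$ has a zero in $(0,T]$. The analogous statement holds for $v_1$.*

Otherwise $w/v_0$ would be a subsolution of an elliptic operator without zeroth-order term. Its maximum would then be attained at $\theta=T$, which is impossible.

**Crossing.** *Let $L^\rho$, $0\le\rho\le\rho_0$, be a continuous family of such operators that coincide on $[\theta_*,\pi/2]$, where $\theta_*$ is the largest zero of $v_1$. Suppose that $v_0$ has no zero in $[0,\theta_*]$ for $\rho=0$, and has one for $\rho=\rho_0$. Then some $L^\rho$ has a smooth radial kernel element $v$ with $v(\theta_*)=0$ and $v(\pi/2)<0$.*

To see this, take the first $\rho$ for which $v_0$ has a zero in $[0,\theta_*]$. Then $v_0\ge0$ on that interval. Zeros are simple, so the zero is $\theta_*$. Hence $v_0$ is a negative multiple of $v_1$.

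## 3. From one degenerate solution to many solutions

In this section $F$ is smooth and elliptic up to the points where exactly one curvature vanishes. This holds in Theorem B, and also for $F=H_{n-1}$. For radial $u$, the curvatures $\kappa_1,\kappa_2$ depend only on $(\theta,u,u')$. Define
$$z(\theta,u,u')=u^{p-1}F\big|_{\kappa_0=0},\qquad Y(\theta,u,u')=u^{p-1}\frac{\partial F}{\partial\kappa_0}\Big|_{\kappa_0=0}>0 .$$

**Proposition 1.** *Let $h$ be a radial solution of a $\Gamma_*$-invariant equation, and let $v$ be a smooth radial element of the kernel of its linearization. Assume that:*

1. *$v$ is negative at some minimum point of $h$;*
2. *$v(\theta_*)=0$ for some $\theta_*\in(0,\pi/2)$, and the equation is (1) for $\theta$ near $\theta_*$;*
3. *$\partial z/\partial u'\neq0$ at $(\theta_*,h(\theta_*),h'(\theta_*))$.*

*Then for every $N$, one can change $f$ smoothly and radially in an arbitrarily small neighbourhood of $\theta_*$ so that the new equation has $N$ $\Gamma_*$-regular solutions with distinct minima. These solutions can be taken arbitrarily $C^0$-close to $h$.*

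*Proof.* **Step 1: a shooting function.** Choose thin tubes $\{\theta\le\theta_0\}$ and $\{\theta\ge\theta_1\}$, with $\theta_0<\theta_*<\theta_1$, on which the linearized Dirichlet problem is uniquely solvable. By the implicit function theorem, each tube carries a smooth one-parameter family of radial solutions through $h$, tangent to $v$.

On $[\theta_0,\theta_1]$, ellipticity lets us write the equation near $h$ as a smooth second-order ODE. Continue the first family by this ODE, obtaining $u_\sigma=h+\sigma v+O(\sigma^2)$.

The Cauchy data at $\theta_1$ of the second family form a curve tangent to $(v,v')$. Choose a defining function for this curve whose differential at $(h,h')$ is $(D,D')\mapsto vD'-v'D$. Let $S(\sigma)$ be its value at the Cauchy data of $u_\sigma$. Then $S(0)=S'(0)=0$.

Zeros of $S$ give solutions on the whole sphere. Simple zeros give $\Gamma_*$-regular solutions, because a radial kernel element must be tangent to the family on each tube. Both statements remain true when $f$ is changed inside $(\theta_0,\theta_1)$.

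**Step 2: needles.** Along $h$, put $\dot z=z_uv+z_{u'}v'$. Since $v(\theta_*)=0\ne v'(\theta_*)$, we have $\dot z(\theta_*)\ne0$. Let $\varsigma\in\{\p1,-1\}$ be its sign. Choose $\theta_+,\theta_-$ near $\theta_*$ with
$$\pm v(\theta_\pm)>0,\qquad \varsigma\,\dot z(\theta_\pm)>0 .$$
Write $z_\pm,\dot z_\pm,Y_\pm$ for the values along $h$ at these points.

Given $c>1$ and $d>0$, a *needle* at $\theta_\pm$ is an interval of length $d\varepsilon^3$ on which $f$ is replaced by the constant
$$z_\pm+\varepsilon c\,|\dot z_\pm| .$$
Insert a fixed finite list of needles, placed consecutively starting at $\theta_+$ and at $\theta_-$. Let $S_\varepsilon$ be the new shooting function.

For $\sigma\in[0,1]$, write the solution that starts like $u_{\varepsilon\sigma}$ as $u=u_{\varepsilon\sigma}+\varepsilon^2D$. Off the needles, $D$ solves an ODE that is smooth in $(\sigma,\varepsilon)$ up to $\varepsilon=0$, where it is the linearized equation.

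On a needle, use the variable $t=(\theta-\theta_\pm)/\varepsilon^3$. For bounded $(D,D')$ we have
$$f-z(\theta,u,u')=\varepsilon|\dot z_\pm|(c-\varsigma\sigma)+O(\varepsilon^2).$$
By the implicit function theorem, the equation gives
$$\kappa_0=\varepsilon\,\frac{|\dot z_\pm|(c-\varsigma\sigma)}{Y_\pm}+O(\varepsilon^2)>0 .$$
Since $u''+u=1/\kappa_0$, it follows that
$$\frac{dD}{dt}=\varepsilon^3D',\qquad \frac{dD'}{dt}=\frac{Y_\pm}{|\dot z_\pm|(c-\varsigma\sigma)}+O(\varepsilon).$$
The right sides are again smooth in all variables up to $\varepsilon=0$.

So in the limit, the needle makes the Wronskian $vD'-v'D$ jump by
$$\frac{v(\theta_\pm)\,Y_\pm\,d}{|\dot z_\pm|(c-\varsigma\sigma)} .$$
Between needles, the Wronskian is multiplied by positive factors that are independent of $\sigma$. Smooth dependence of ODEs on parameters now gives
$$\varepsilon^{-2}S_\varepsilon(\varepsilon\sigma)\longrightarrow \tfrac12S''(0)\sigma^2+\sum_j\frac{b_j}{c_j-\varsigma\sigma}\qquad\text{in }C^1[0,1].\tag{5}$$
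The numbers $b_j$ can be any nonzero reals. The choice of $\theta_\pm$ sets the sign of $b_j$, and $d_j$ sets its size.

**Step 3: choice of needles.** Fix distinct $\sigma_1,\dots,\sigma_N\in(0,1)$ and distinct $c_0,\dots,c_N>1$. By partial fractions, the sum in (5) can be made equal to
$$M\,\frac{\prod_{i=1}^N(\sigma-\sigma_i)}{\prod_{j=0}^N(c_j-\varsigma\sigma)} .$$
For large $M$, the limit in (5) has $N$ distinct simple zeros $\hat\sigma_i\in(0,1)$. Hence $S_\varepsilon$ has $N$ simple zeros for small $\varepsilon$.

The corresponding solutions equal $h+\varepsilon\hat\sigma_iv+o(\varepsilon)$, uniformly on the sphere. Their minima are
$$\min h+\varepsilon\hat\sigma_i\min_{\{h=\min h\}}v+o(\varepsilon),$$
and these are distinct by assumption 1.

Now fix $\varepsilon$ and smooth the jumps of $f$ by interpolating over very short intervals. Since $F$ is increasing in $\kappa_0$, the value of $\kappa_0$ on these intervals stays in a fixed compact subset of $(0,\infty)$. So the right side of the ODE and its derivatives in $(u,u')$ stay bounded as the intervals shrink. The shooting function therefore changes arbitrarily little in $C^1$, and the solutions change arbitrarily little in $C^0$. The $N$ simple zeros and the distinct minima persist. ∎

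## 4. Proof of Theorem B

Take $a=n-2$ and $b=1$. For each support function $h$ below, we define $f$ by (1).

### The unit sphere

At $h=1$, the operator $L$ is a positive multiple of $\Delta+\Lambda$. Here $\Lambda=n$ if $p=1$, and $\Lambda=n(k+1-p)/k$ in the homogeneous case. Thus $0<\Lambda\le n$. On radial functions, $\Delta v=(\mu v')'/\mu$ with $\mu=\cos^a\theta\sin\theta$.

The solution $v_1$ has a zero. Otherwise $\mu v_1'=\Lambda\int_\theta^{\pi/2}\mu v_1$ would be bounded below by a positive constant near $\theta=0$, and this would force $v_1\to-\infty$. Let $\theta_*$ be the largest zero of $v_1$.

The solution $v_0$ is positive on $[0,\theta_*]$. Otherwise, cutting off $v_0$ and $v_1$ at their zeros would give two even functions, supported on non-overlapping sets, with Rayleigh quotient $\Lambda$. This is impossible, because the first nonzero eigenvalue of $-\Delta$ on even functions is $2(n+1)>\Lambda$.

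We also have $a\tan^2\theta_*\ne1$. Otherwise $w=\sqrt a\sin\theta-\cos\theta$ would vanish at $\theta_*$ and be positive beyond it, and there
$$(\Delta+\Lambda)w\le(\Delta+n)w=-\frac{\sqrt a\;w}{\sin\theta\cos\theta}<0 .$$
But Green's identity would give $\int_{\theta_*}^{\pi/2}\mu v_1(\Delta+\Lambda)w=0$, a contradiction.

At $h=1$, the symmetry of $F$ shows that $\partial z/\partial u'$ is a positive multiple of $a\tan\theta-\cot\theta$. So assumption 3 of Proposition 1 holds at $\theta_*$.

### Flattening

Fix a smooth cutoff $0\le\chi(\theta)\le1$, equal to $1$ near $0$ and compactly supported in $[0,\theta_*)$. With $q$ as in (4), put
$$h^\rho=1+\rho\chi q .$$
We have $W_q>0$, and $q$ is bounded in $C^2$ on the support of $\chi'$, uniformly in $\delta$. Hence, for any sufficiently small $\rho_0\in(0,1)$, we have $W_{h^\rho}\ge g/2$ for all $\rho\in[0,\rho_0]$ and all $\delta$. Fix such a $\rho_0$.

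**Claim.** *For $\rho=\rho_0$ and small $\delta$, the solution $v_0$ has a zero in $(0,\theta_*)$.*

We work where $\chi=1$ and $\theta\le\pi/3$. There
$$r_0=1+\frac{\rho_0\delta^2}{q^3},\qquad r_1=1+\frac{\rho_0\delta^2}q,\qquad r_2=1+\frac{\rho_0}q .$$
So $\kappa_0,\kappa_2\in[0,1]$ and $\kappa_1\in[\frac12,1]$. This is a compact subset of $\mathcal C$.

Fix $\lambda\ge1$, to be chosen below, and put $w=1-\lambda q$ on $[0,\delta^{3/4}]$. As $\delta\to0$, uniformly on this interval,
$$\kappa_0,\kappa_2\to0,\qquad \kappa_1\to1,\qquad \omega_0,\omega_2\to0 .$$
For the variation $w$ we have $\alpha_1\to1$ and $w/h\to1$, while $\alpha_0$ and $\alpha_2$ remain bounded. By (3), $Lw$ tends to the value of $\omega_1-(p-1)F$ at $\kappa=(0,0,1,\dots,1)$. This value is positive, by ellipticity if $p=1$ and by Euler's identity in the homogeneous case. So $Lw>0$ for small $\delta$.

At $\theta=\delta^{3/4}$ we have $(\xi,\eta)\to(1,-\lambda)$. Continue $w$ from there as a solution of $Lw=0$, matching first derivatives. For $\theta\ge\delta^{3/4}$ and small $\delta$,
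$$x\ge\tfrac12,\qquad y\ge\tfrac12\rho_0,\qquad \omega_0\ge c/r_0$$
with a fixed $c>0$. By (2) and (3),
$$|(\xi,\eta)'|\le Cr_0^2\,|(\xi,\eta)|,$$
where $C$ is independent of $\delta$ and $\lambda$. Moreover,
$$\int_{\delta^{3/4}}^Tr_0^2\,d\theta\le2T+O(\delta^{1/4}).$$

Choose $T\in(0,1)$ so small that $\chi=1$ on $[0,T]$ and $e^{3CT}\le5/4$. Take $\lambda=4/T$. For small $\delta$, Gronwall's inequality gives $\eta\le-\lambda/2$ on $[\delta^{3/4},T]$. Since $(w/\cos\theta)'=\eta/\cos^2\theta$, we obtain
$$\frac{w(T)}{\cos T}\le1-\frac{\lambda T}2+o(1)<0 .$$
Comparison proves the claim.

### Conclusion

Fix such a $\delta$. Crossing gives $\rho\le\rho_0$ and a kernel element $v$ at $h^\rho$ with $v(\theta_*)=0$ and $v(\pi/2)<0$. On a neighbourhood of $[\theta_*,\pi/2]$ we have $h^\rho=1=\min h^\rho$. So all three assumptions of Proposition 1 hold. Finally, $|h^\rho-1|\le\rho_0$, and $\rho_0$ can be arbitrarily small. The Reduction completes the proof. ∎

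## 5. Rapidly oscillating equations

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\langle\cdot\rangle$ denote the mean over $s\in\mathbb T$. For a covector $\zeta$, write $\zeta^2=\zeta\otimes\zeta$.

Let $Z\subset\Omega\subset\mathbb S^n$ be $\Gamma$-invariant sets, with $Z$ compact and $\Omega$ open. Let $\psi:\Omega\to\mathbb T$ be smooth, with $d\psi$ invariant and nowhere zero. Let $E_s$, $s\in\mathbb T$, be a smooth family of invariant equations that is independent of $s$ for $\nu\notin Z$.

Suppose we are given smooth invariant reference data $u^0(\nu)$, $W^0(\nu)$, $\tau^0(\nu,s)$ over $\Omega$ such that
$$E_s(\nu,u^0,W^0+\tau^0d\psi^2)=0,\qquad\langle\tau^0\rangle=0,\qquad \tau^0=0\ \text{ off }Z .$$
By ellipticity, for $(u,W)$ near $(u^0,W^0)$ there is a unique $\tau(\nu,u,W,s)$ near $\tau^0$ with
$$E_s(\nu,u,W+\tau\,d\psi^2)=0.$$

Define the *average of $E_s$ along $d\psi$* by $\bar E=-\langle\tau\rangle$. Its differential in $(u,W)$ is
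$$d\bar E=\Big\langle\frac{dE_s}{\mathsf a}\Big\rangle,\qquad \mathsf a=\partial_WE_s[d\psi^2]>0,\tag{6}$$
where the right side is evaluated at $W+\tau\,d\psi^2$. So $\bar E$ is elliptic. Over $\Omega\setminus Z$, near the reference data, it has the same zero set as $E_s$. We extend it by $E_s$ to the rest of the sphere, joining the two defining functions with an invariant cutoff.

**Proposition 2.** *Let $\Gamma_m\subset\Gamma$ be closed subgroups that leave $m\psi:\Omega\to\mathbb T$ invariant. Assume that every element of $\Gamma$ is a limit of elements of $\Gamma_m$ as $m\to\infty$. Let $u$ be a $\Gamma$-regular solution of $\bar E$. Then for all large $m$, the equation $E_{m\psi(\nu)}$ has a $\Gamma_m$-regular solution $u_m$, and $u_m\to u$ uniformly.*

*Proof.* Put $\varepsilon=1/m$.

**Step 1: an approximate solution.** Consider
$$U(\nu)=A(\nu)+\varepsilon^2B(\nu,m\psi(\nu)),$$
where $A(\nu)$ and $B(\nu,s)$ are smooth and invariant, and $B=0$ off $Z$. Then $W_U$ is the value at $s=m\psi$ of
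$$\mathcal W=W_A+B_{ss}\,d\psi^2+\varepsilon\big(d\psi\otimes dB_s+dB_s\otimes d\psi+B_s\nabla d\psi\big)+\varepsilon^2W_B .$$
We solve $E_s(\nu,A+\varepsilon^2B,\mathcal W)=0$ order by order in $\varepsilon$, treating $s$ as an independent variable.

At order zero, take $A=u$, and let $B$ have mean zero and satisfy $B_{ss}=\tau(\nu,u,W_u,s)$. This is possible because the right side has mean zero, and it vanishes off $Z$.

The linearization at this solution, for $\varepsilon=0$, is
$$(\dot A,\dot B)\longmapsto \mathcal L_s\dot A+\mathsf a\dot B_{ss},\qquad \mathcal L_sw=\partial_WE_s[W_w]+(\partial_uE_s)\,w.\tag{7}$$
For a function $R(\nu,s)$ that is independent of $s$ off $Z$, put $\langle R\rangle_*=\langle R/\mathsf a\rangle/\langle1/\mathsf a\rangle$ on $\Omega$, and $\langle R\rangle_*=R$ off $Z$. By (6), the operator $\bar Lw=\langle\mathcal L_sw\rangle_*$ is the linearization of $\bar E$ at $u$.

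Every smooth invariant $R$ of this kind lies in the image of (7). First solve $\bar L\dot A=\langle R\rangle_*$, which is possible because $u$ is regular. Then solve
$$\dot B_{ss}=(R-\mathcal L_s\dot A)/\mathsf a,$$
whose right side has mean zero and vanishes off $Z$.

By induction on the order, we obtain $A$ and $B$, polynomial in $\varepsilon$, whose residual is $\varepsilon^6$ times a smooth function of $(\nu,s,\varepsilon)$. Let $U_m$ be the resulting $\Gamma_m$-invariant function. Let $L_m$ be the linearization of $E_{m\psi}$ at $U_m$. The coefficients of $L_m$ are smooth functions of $(\nu,m\psi,\varepsilon)$, and $L_m$ is elliptic uniformly in $m$.

**Step 2: a uniform estimate.** We claim that for large $m$ and all $\Gamma_m$-invariant $v$,
$$\|v\|_\infty\le C\|L_mv\|_\infty.\tag{8}$$
If not, there is a sequence with $m\to\infty$, $\|v_m\|_\infty=1$ and $L_mv_m\to0$ uniformly. By the Krylov–Safonov Hölder estimate, a subsequence converges uniformly to a nonzero $\Gamma$-invariant function $v$.

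Let $w$ be any smooth test function, not necessarily invariant. Choose $B^w$ of mean zero with $\mathcal L_sw+\mathsf aB^w_{ss}=\bar Lw$. Then $w_m=w+\varepsilon^2B^w(\nu,m\psi)$ satisfies $w_m\to w$ and $L_mw_m\to\bar Lw$ uniformly.

Suppose $v-w$ has a strict local maximum, with value zero, at $\nu_0$. Evaluating $L_m(v_m-w_m)$ at nearby maxima of $v_m-w_m$ gives $\bar Lw(\nu_0)\ge0$. The same argument applies to minima. So $v$ is a viscosity solution of $\bar Lv=0$, and is therefore smooth. This contradicts the regularity of $u$ and proves (8).

**Step 3: an exact solution.** Put
$$\|R\|_\varepsilon=\|R\|_\infty+\varepsilon^{1/2}[R]_{C^{0,1/2}},\qquad \|v\|_X=\|v\|_\varepsilon+\|W_v\|_\varepsilon.$$
Schauder estimates on balls of radius $\varepsilon$, together with (8), give
$$\|L_m^{-1}R\|_X\le C\varepsilon^{-2}\|R\|_\varepsilon$$
for $\Gamma_m$-invariant $R$.

The equation for $U_m+v$ has the form $L_mv=R_m+Q_m(v)$, where $\|R_m\|_\varepsilon\le C\varepsilon^6$ and $Q_m(0)=0$. The norm $\|\cdot\|_\varepsilon$ is submultiplicative, and smooth functions of $(\nu,m\psi,\varepsilon)$ are bounded in it. So for $v,\tilde v$ small in $X$,
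$$\|Q_m(v)-Q_m(\tilde v)\|_\varepsilon\le C(\|v\|_X+\|\tilde v\|_X)\,\|v-\tilde v\|_X .$$
For large $m$, the map $v\mapsto L_m^{-1}(R_m+Q_m(v))$ therefore sends the ball $\|v\|_X\le\varepsilon^3$ to itself, with Lipschitz constant $O(\varepsilon)$. Its fixed point gives a solution $u_m$, which is smooth by elliptic regularity. The same Lipschitz bound shows that the linearization at $u_m$ is invertible. ∎

## 6. Proof of Theorem A for $k=n-1$

Now let $p=1$, $a=1$ and $b=n-2$. The curvature function is
$$H_{n-1}=\frac{\operatorname{tr}W}{\det W}.$$
Put $\beta_i=r_i/\operatorname{tr}W$. After division by $H_{n-1}$, the weights in (3) are
$$\omega_0=1-\beta_0,\qquad\omega_1=a(1-\beta_1),\qquad\omega_2=b(1-\beta_2).$$

We use the base solution
$$h=q+\tilde q,\qquad \tilde q(\theta)=q(\pi/2-\theta).$$
As $\delta\to0$, the body tends to a product of unit balls. Since $q^2+\tilde q^2$ is constant, $h$ attains its minimum at $\theta=0$ and $\theta=\pi/2$. By (4), $r_0\le r_1+r_2$, so $\omega_0\ge1/2$.

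### Step 1: the original linearization has no crossing

Put $\alpha=a\alpha_1+b\alpha_2$. By (2), a solution of $Lv=0$ satisfies
$$(a\beta_1+b\beta_2)\alpha_0=a\beta_1\alpha_1+b\beta_2\alpha_2-\alpha,$$
$$\alpha_1'=(\alpha_0-\alpha_1)\frac{x'}x,\qquad \alpha_2'=(\alpha_0-\alpha_2)\frac{y'}y.$$

We claim that $\alpha_2<0<\alpha$ on $[0,\pi/2)$ for $v=v_0$. At $\theta=0$ we have $\alpha_1>0$ and $\alpha_0=\alpha_2$. So $\alpha_2<0$ by (3), and $\alpha=a\beta_1(\alpha_1-\alpha_2)>0$. Consider a first point where the claim fails. There $(\alpha_1,\alpha_2)\ne(0,0)$, and there are two cases.

* If $\alpha_2=0$, then $\alpha_1>0$. Hence $\alpha_0<0$ and $\alpha_2'<0$.
* If $\alpha=0$ and $\alpha_2<0$, then $\alpha_2<\alpha_0<\alpha_1$. Hence $\alpha'>0$.

Neither can happen at a first failure, which proves the claim. Symmetrically, $\alpha>0$ on $(0,\pi/2]$ for $v=v_1$.

At a zero of $v$ we have $\alpha=v'J$, where
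$$J=\frac{b\cos\theta}y-\frac{a\sin\theta}x$$
is strictly decreasing. Step 2 shows that $v_1$ has a largest zero $\theta_*$ for small $\delta$. There $v_1'>0$, so $J(\theta_*)>0$. At the first zero of $v_0$, if there is one, we have $J<0$. Also $z=r_1^{-a}r_2^{-b}$ gives $\partial z/\partial u'=-zJ$. Hence
$$v_0>0\ \text{ on }[0,\theta_*],\qquad \frac{\partial z}{\partial u'}\neq0\ \text{ at }\theta_*.\tag{9}$$

### Step 2: location of $\theta_*$

Let $I_\delta=[\delta^{3/4},\pi/2-\delta^{3/4}]$. On this interval the monotone functions $x,y$ tend uniformly to $1$, and solutions of $Lv=0$ satisfy $|\alpha_0|\le C|(\xi,\eta)|$. By (2) and Gronwall's inequality, for solutions with bounded initial data,
$$(\xi,\eta)\text{ varies by }o(1)\text{ on }I_\delta.\tag{10}$$

Fix $0<\lambda'<b$, and put $w=q-\lambda'\tilde q$ on $[\pi/2-\delta^{3/4},\pi/2]$. There $r_0,r_1\to\infty$ and $r_2\to1$, so $\omega_2\to b$ and $\omega_0+\omega_1\to1$. Also $\alpha_2\to1$ and $\alpha_0,\alpha_1\to-\lambda'$. Thus $Lw\to b-\lambda'>0$.

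Continue $w$ over $I_\delta$ as a solution. By (10), it tends to $\sin\theta-\lambda'\cos\theta$. By Comparison, $\theta_*$ exists for small $\delta$. Letting $\lambda'\uparrow b$ gives
$$\liminf_{\delta\to0}\tan\theta_*\ge b.\tag{11}$$

### Step 3: a twice-averaged equation

Let $\varphi$ be the angle on the factor $\mathbb S^a=\mathbb S^1$. Put
$$t=\theta/\delta,\qquad Z=\{1\le t\le2\},\qquad\Omega=\{\tfrac12<t<3\},\qquad \psi=\varphi+\delta^{-1/2}\theta .$$
Over $\Omega$, we write forms as matrices in a $W_h$-orthonormal coframe beginning with
$$e^0=\sqrt{r_0}\,d\theta,\qquad e^1=\sqrt{r_1}\cos\theta\,d\varphi .$$
Thus $W_h=I$, and $d\psi$ is a positive multiple of $\zeta=ce^0+e^1$, where $c=\cos\theta\sqrt{r_1/(\delta r_0)}$. As $\delta\to0$, locally uniformly in $t>0$,
$$c\to c_*=(1+t^2)^{3/4},\qquad \beta_0\to\beta=\frac1{1+b(1+t^2)},\qquad\beta_1\to0,\qquad b\beta_2\to1-\beta.\tag{12}$$

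We will choose small smooth functions $\tau_1(t,s)$ and $\tau_2(t,s,s')$, independent of $\delta$ and supported in $1<t<2$. They will have mean zero in $s$ and in $s'$, respectively. Define
$$f(\nu,s,s')=H_{n-1}\ \text{ evaluated at the form }\ W_h+\tau_1\zeta^2+\tau_2(e^0)^2 .$$
Off $Z$, this is just the value of $H_{n-1}$ for $h$.

First average the equation $H_{n-1}=f(\nu,s,s')$ in $s'$ along $d\theta$, with reference form $W_h+\tau_1\zeta^2$. This gives a family $E_s$. Then average $E_s$ in $s$ along $d\psi$, with reference form $W_h$. The result is a $\Gamma_*$-invariant equation $\bar E$, solved by $h$, which is of the form (1) off $Z$. We now compute its linearization at $h$.

In our coframe, let $D(W)=\det W$, and let $D_0(W)$ be the minor obtained by deleting row and column $0$. Let
$$T(W)=\operatorname{tr}\big(\operatorname{diag}(\beta_0,\beta_1,\beta_2,\dots,\beta_2)\,W\big).$$
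Then $H_{n-1}$ is a positive multiple of $T/D$. Up to a positive factor, the linearization of the unaveraged equation at $W+\tau_2(e^0)^2$ is the linear form
$$(T+\tau_2\beta_0)(dD+\tau_2\,dD_0)-(D+\tau_2D_0)\,dT,$$
with all terms evaluated at $W$. Its value on $(e^0)^2$ is $TD_0-\beta_0D$, which is independent of $\tau_2$. So by (6), the linearization of $E_s$ is a positive multiple of
$$\ell_s=T\,dD-D\,dT+\beta_0V\,dD_0\quad\text{at }W=I+\tau_1\zeta^2,$$
where $V(t,s)$ is the mean of $\tau_2^2$ in $s'$. By (6) again, the linearization of $\bar E$ is
$$\bar\ell=\Big\langle\frac{\ell_s}{\ell_s(\zeta^2)}\Big\rangle .$$
On radial functions it has the form $\bar\omega_0\alpha_0+\bar\omega_1\alpha_1+\bar\omega_2\alpha_2$.

Consider the matrix $A=\operatorname{diag}(-1,b,-1,\dots,-1)$, and put
$$\mathcal G(t)=\lim_{\delta\to0}\bar\ell(A)=\lim_{\delta\to0}\,(b\bar\omega_1-\bar\omega_0-\bar\omega_2).$$
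In the limit (12), at $W=I+\tau_1\zeta^2$, we have
$$D=1+(1+c_*^2)\tau_1,\qquad T=1+\beta c_*^2\tau_1,$$
$$dD(A)=-1-(1+b)\tau_1,\qquad dT(A)=-1,\qquad dD_0(A)=-b\tau_1,$$
$$dD(\zeta^2)=1+c_*^2,\qquad dT(\zeta^2)=\beta c_*^2,\qquad dD_0(\zeta^2)=1 .$$
With $K=(1-\beta)c_*^2>0$, this gives
$$\frac{\ell_s(A)}{\ell_s(\zeta^2)}=G\,\tau_1-\frac{(1+b)\beta c_*^2}{K+1+\beta V}\,\tau_1^2,\qquad G=\frac{K-b(1+\beta V)}{K+1+\beta V}.\tag{13}$$

The key point is that $G$ is strictly decreasing in $V$. So the two oscillations can be correlated to make the mean of (13) positive. Take a small nonzero $\chi\in C_c^\infty(1,2)$, and set
$$\tau_2=\chi(t)\sin s\,\sin s',\qquad \tau_1=\gamma\,(G-\langle G\rangle),$$
with a small constant $\gamma>0$. Then $V=\frac12\chi^2\sin^2s$, so $G$ is nonconstant in $s$ exactly where $\chi\ne0$. By (13),
$$\mathcal G\ge(\gamma-C\gamma^2)\,\big\langle(G-\langle G\rangle)^2\big\rangle .$$
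Fix $\chi$ and $\gamma$ so small that all the reference forms are positive definite, the limit of $\bar\omega_0$ is positive, and $C\gamma<1$. Then
$$\mathcal G\ge0,\qquad \mathcal G\not\equiv0.\tag{14}$$
For $t\notin[1,2]$, the weights $\bar\omega_i$ are proportional to $\omega_i$, and (12) gives $\mathcal G=0$.

### Step 4: the averaged equation has a crossing

Let $\bar L$ be the linearization of $\bar E$ at $h$. Fix $0<\lambda<1/b$, and put $w=\tilde q-\lambda q$ on $[0,\delta]$. As in Step 2, on this interval
$$\bar Lw=Lw\to1-\lambda b>0 .$$
Continue $w$ beyond $\delta$ as a solution of $\bar Lw=0$.

On $[\delta,\delta^{3/4}]$, use $y$ as the independent variable. For fixed $t$ we have $y\to t/\sqrt{1+t^2}$, and the range of $y$ tends to $[1/\sqrt2,1]$. Also $x\to1$ uniformly. By (2), the system is
$$\frac{d\xi}{dy}=-\tan\theta\,\frac{d\eta}{dy},\qquad \bar\omega_0\frac{d\eta}{dy}+\bar\omega_1\frac\xi x+\bar\omega_2\frac\eta y=0 .$$
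The ratios $\bar\omega_i/\bar\omega_0$ are uniformly bounded, and they converge pointwise for $y<1$. So the solutions converge as $\delta\to0$.

In the limit, $\xi=1$, and $\hat\eta=\eta+y/b$ satisfies
$$\bar\omega_0\frac{d\hat\eta}{dy}+\bar\omega_2\frac{\hat\eta}y=-\frac{\mathcal G}b,\qquad \hat\eta\Big(\frac1{\sqrt2}\Big)=\frac{1/b-\lambda}{\sqrt2}.$$
By (14), $\hat\eta(1)<0$ if $\lambda$ is close enough to $1/b$. Fix such a $\lambda$. Then at $\theta=\delta^{3/4}$ we have $(\xi,\eta)\to(1,-\lambda_*)$ with $\lambda_*>1/b$.

By (10), $w$ tends to $\cos\theta-\lambda_*\sin\theta$ on $I_\delta$. Choose $\theta^\sharp$ with $1/\lambda_*<\tan\theta^\sharp<b$. For small $\delta$ we have $w(\theta^\sharp)<0$, and (11) gives $3\delta<\theta^\sharp<\theta_*$. By Comparison, the solution $v_0$ of $\bar L$ has a zero in $(0,\theta_*)$. Fix such a $\delta$.

Now replace $(\tau_1,\tau_2)$ by $(\rho\tau_1,\rho\tau_2)$, with $0\le\rho\le1$. All the resulting averaged equations are solved by $h$, and they coincide off $Z$. For $\rho=0$ we have (9). By Crossing, for some $\rho$ the linearization has a radial kernel element $v$ with $v(\theta_*)=0$ and $v(\pi/2)<0$. Fix this $\rho$.

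### Step 5: conclusion

The three assumptions of Proposition 1 now hold, by (9) and because $h$ is minimal at $\pi/2$. After changing $f$ near $\theta_*$, away from $\Omega$, the twice-averaged equation has $N$ $\Gamma_*$-regular solutions with distinct minima.

Apply Proposition 2 to each of them, with phase $\psi$ and groups
$$\Gamma=SO(2)\times O(n-1),\qquad\Gamma_m=\mathbb Z_m\times O(n-1).$$
For a large even $m$, the equation $E_{m\psi}$ has $N$ $\Gamma_m$-regular solutions with distinct minima. Fix this $m$.

The equation $E_{m\psi}$ is itself the average in $s'$, along $d\theta$, of $H_{n-1}=f(\nu,m\psi,s')$. Apply Proposition 2 again, now with phase $\theta$ and with all the groups equal to $\mathbb Z_m\times O(n-1)$. For large $m'$, the equation
$$H_{n-1}=f\big(\nu,\,m\psi(\nu),\,m'\theta(\nu)\big)$$
has $N$ regular solutions with distinct minima.

The right side is a smooth positive function on $\mathbb S^n$, and the symmetry group contains $-I$ because $m$ is even. The Reduction proves Theorem A for $k=n-1$. The cases $k\le n-2$ follow from Theorem B. ∎
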